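\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\HH}{{\bf H}^3}
\newcommand{\Chat}{\widehat{\bf C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\til}{\widetilde}

\title{The Ahlfors measure theorem for geometric limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\label{introduction}

In this paper we prove the Ahlfors measure conjecture for every geometric
limit of a sequence of isomorphic, finitely generated Kleinian groups. All
our Kleinian groups are torsion-free.

The limit set of a finitely generated Kleinian group either has measure
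zero or is the whole sphere, and in the second case the geodesic flow of
the quotient is ergodic. Canary \cite{canary} proved this for topologically
tame groups, and Agol \cite{agol} and Calegari and Gabai \cite{cg} proved
that finitely generated groups are tame. Geometric limits lie outside the
scope of these results. Even a limit of quasifuchsian groups of fixed genus
may be infinitely generated and have infinitely many wild ends (see Ohshika
and Soma \cite{os}), and for general infinitely generated groups the
dichotomy is false.

We define the {\em genus} of a finitely generated Kleinian group $\Gamma$
to be the Heegaard genus of a compact core for $\HH/\Gamma$. Our main
result is that a bound on the genus carries the dichotomy to the limit.

\medskip\noindent
{\bf Theorem \ref{main}:} {\em Let $\{\Gamma_j\}$ be a sequence of
non-elementary, finitely generated Kleinian groups of bounded genus which
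converges geometrically to a Kleinian group $\Gamma$, and suppose that
$\{\Lambda(\Gamma_j)\}$ converges in the Hausdorff topology to
$\Lambda_\infty$. Then either
\begin{enumerate}
\item $\Lambda_\infty$, and hence its subset $\Lambda(\Gamma)$, has measure
zero; or
\item $\Lambda(\Gamma)=\Chat$ and the geodesic flow of $\HH/\Gamma$ is
ergodic.
\end{enumerate}}

The genus is bounded when the groups $\Gamma_j$ are isomorphic, and the
limit sets always converge along a subsequence. We do not assume algebraic
convergence or incompressibility of the boundary, and cusps and short
geodesics are unrestricted. The theorem also applies to closed manifolds of
bounded Heegaard genus and to increasing unions of free groups of bounded
rank. By compactness, it gives versions of the Ahlfors measure theorem and
of Liouville's theorem which are uniform over all groups of a given genus
(Corollary \ref{uniform}).

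Anderson and Canary \cite{ac} used the harmonic measures of the components
of the domain of discontinuity to define the visual core, as a tool for
comparing algebraic and geometric limits. Theorem \ref{main} shows that no
harmonic measure is lost in a geometric limit, unless all of it is. In
Section \ref{visual} we use this to determine the limit of the visual cores
along the sequence.

We now describe the closest earlier work. Brock, Bromberg, Evans and Souto
\cite{bbes} proved the Ahlfors conjecture for {\em algebraic} limits of
geometrically finite groups. Ohshika and Soma \cite{os} classified the
geometric limits of Kleinian surface groups by means of bi-Lipschitz
models, and deduced that these limits have countably many ends and bounded
injectivity radius in the convex core. Upper bounds for the radius of an
embedded ball were obtained by Bachman, Cooper and White \cite{bcw} for
closed manifolds of given Heegaard genus, and by Bowditch \cite{bowditch}
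for convex cores of given topological type. In the situation of Theorem
\ref{main}, such a bound says that $\Gamma$ is non-trivial when
$\Lambda_\infty=\Chat$. It does not by itself give ergodicity, as one sees
from a ${\bf Z}^3$-cover of a closed manifold.

The argument of Thurston and Canary for a tame manifold uses surfaces of
bounded area exiting each end. We obtain no description of the ends of the
limit, and use a cardinality argument instead. In Section \ref{sweepouts}
we sweep out the approximating convex cores by sets of bounded perimeter.
If the limit manifold has a Green's function, then each set of finite
perimeter in it has a flux at infinity, and in Section \ref{flux} we see
that this flux takes only countably many values. In Section \ref{limits} we
show that, if $\Lambda_\infty$ has positive measure, the sweepouts force
the flux to take every value in an interval.

The argument gives no explicit constants. It also uses the density theorem,
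and hence tameness, so it is not a new proof of the finitely generated
case.

\section{Sweepouts of the convex core}
\label{sweepouts}

We first fix notation. A {\em Kleinian group} $\Gamma$ is a discrete,
torsion-free subgroup of ${\rm PSL}_2({\bf C})$. We write $\Lambda(\Gamma)$
for its limit set, $\Omega(\Gamma)$ for its domain of discontinuity, and
${\cal C}(N)$ for the convex core of $N=\HH/\Gamma$. If $\Gamma$ is
finitely generated, then $N$ has a compact core, which is unique up to
homeomorphism \cite{mms}. The {\em genus} of $\Gamma$ is the least genus of
a surface splitting this core into two compression bodies, where
handlebodies count as compression bodies.

For a locally integrable function $f$ on $N$, let $\|Df\|$ denote its total
variation. The {\em perimeter} of a measurable set $X$ is $P(X)=\|D1_X\|$,
and $P(X;U)$ is the part of it which lies in an open set $U$. We refer to
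\cite{afp} for the standard properties of functions of bounded variation.

A {\em $w$-sweepout} of a measurable set $C\subset N$ is a finite sequence
of measurable sets $\emptyset=X_0,X_1,\ldots,X_n=C$ in $N$ such that
\[ P(X_i)\le w \quad\mbox{and}\quad \vol(X_{i-1}\sd X_i)\le w
\qquad (1\le i\le n). \]
The sets need not be nested, nor contained in $C$.

We will twice use a familiar isoperimetric inequality. Let $E$ be the
quotient of $\HH$ by an abelian Kleinian group. If the group is trivial,
let $r$ be the distance from a point of $E$. If it is loxodromic, let $r$
be the distance from the closed geodesic. If it is parabolic, let $r$ be a
Busemann function tending to $-\infty$ in the cusp.

\begin{lemma}\label{elementary}
If a locally integrable function $f$ on $E$ vanishes on $\{r\ge r_0\}$ for
some $r_0$, then $\|f\|_1\le\frac12\|Df\|$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{elementary}]
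We may assume that $\|Df\|$ is finite. The volume density $J(r)$ along the
gradient lines of $r$ is $\sinh^2r$, $\sinh r\cosh r$ or $e^{2r}$. In each
case $J'\ge 2J$, so that $\int_{r<s}J\,dr\le J(s)/2$. On almost every line,
$|f(r)|$ is bounded by the variation of $f$ beyond $r$. Hence
$\int|f|J\,dr\le\frac12\int J\,|df|$, and we integrate over the lines.
\end{proof}

The next proposition is the only place where the genus is used. The idea of
straightening a Heegaard sweepout appears in \cite{bcw}, and triangulations
of bounded width are built from Heegaard splittings by Husz\'ar and Spreer
\cite{hs}. We need in addition to end exactly at the convex core.

\begin{proposition}\label{width}
For each $g$ there is a constant $w=w(g)$ such that, if $\Gamma$ is a
non-elementary, geometrically finite Kleinian group of genus at most $g$,
then the convex core of $N=\HH/\Gamma$ has a $w$-sweepout.
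\end{proposition}

\begin{proof}[Proof of Proposition \ref{width}]
In this proof, ``bounded'' means bounded in terms of $g$. We may assume
that $C={\cal C}(N)$ has non-empty interior, since otherwise it has zero
volume and zero perimeter.

We regard Lipschitz chains with integer coefficients as currents. A
$3$-chain is then a compactly supported, integer-valued function $u$,
namely its local degree, and $\|Du\|$ is the mass of $\partial u$. The
{\em straightening} $\str(\sigma)$ of a singular simplex $\sigma$ is
obtained by lifting $\sigma$ to $\HH$, taking the oriented geodesic simplex
with the same vertices, and projecting back. Straightening commutes with
$\partial$ and preserves homology classes. A straight triangle has area at
most $\pi$, and a straight tetrahedron has volume less than $2$. In a
triangulation of a surface, we allow the edges and vertices of a triangle
to be identified with one another.

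\smallskip
{\em Step 1: a triangulation of the boundary.} In its path metric,
$\partial C$ is a hyperbolic surface of finite area, possibly empty or
disconnected \cite{em}. Removing small horoball neighborhoods of the cusps
from $C$ leaves a compact core $C_0$. Its boundary $F$ consists of a
truncation of $\partial C$, one horospherical annulus for each rank one
cusp, and one horospherical torus for each rank two cusp. The genera of the
components of $F$ are positive and sum to at most $2g$. In particular,
$\partial C$ has bounded area.

By Bers' theorem \cite{buser}, $\partial C$ has a pants decomposition whose
curves have length at most a constant $L=L(g)$. Each pair of pants is the
double, along three seams, of a right-angled hexagon whose other three
sides have length at most $L/2$ or are ideal points. Consider a triangle
with one vertex on each of these other sides. Each side of the triangle is
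within $L/2$ of a seam, so its incenter is within $1+L/2$ of all three
seams. Joining the incenter to an interior point of each seam and doubling,
we obtain a theta graph of bounded length which is a spine of the pair of
pants. Let $\Theta$ be the union of these spines.

We take the cusp neighborhoods so small that they miss $\Theta$, that
$\vol(C-C_0)\le 1$, and that the horospherical part of $F$ has area at most
$1$. Then $F$ has bounded area, and cutting $F$ along $\Theta$ gives a
bounded number of {\em pieces}. Each piece is either a cusp torus or an
annulus with two edges on each boundary component. Divide each torus into
two triangles and each annulus into four. This gives a triangulation $\tau$
of $F$ with a bounded number of triangles.

\smallskip
{\em Step 2: $\str(\tau)-F$ bounds a chain of bounded volume.} For each
edge $e$ of $\Theta$, coning a lift of $e$ to one of its endpoints gives a
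$2$-chain $d_e$ with $\partial d_e=\str(e)-e$, whose area is at most the
length of $e$. We set $d_{-e}=-d_e$. For each piece $Q$, consider the cycle
\[ z_Q=\str(\tau|_Q)-Q-\sum_{e\subset\partial Q}d_e, \]
where the edges carry the boundary orientation. The image of $\pi_1(Q)$ in
$\Gamma$ is abelian, and $z_Q$ lifts to a cycle of bounded area in the
corresponding cover $E$ of $N$. This lift is null-homologous. Indeed, if
$Q$ is an annulus then $H_2(E)=0$, while if $Q$ is a torus the lift is the
difference between a cycle and its straightening. By Lemma
\ref{elementary}, the lift bounds a $3$-chain of bounded $L^1$-norm.

Project these chains to $N$ and let $b$ be their sum. Each edge of $\Theta$
occurs once with each orientation, so the terms $d_e$ cancel. Thus
$\partial b=\str(\tau)-F$, and $\|b\|_1$ is bounded.

\smallskip
{\em Step 3: the sweepout.} Let $C_0=W_1\cup_\Sigma W_2$ be a Heegaard
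splitting of genus at most $g$. There are finitely many compression bodies
of genus at most $g$ up to homeomorphism, so $W_1$ and $W_2$ can each be
triangulated with a bounded number of tetrahedra. We obtain two
triangulations $\tau_1$ and $\tau_2$ of $\Sigma$, and a triangulation
$\tau'$ of $F$.

Two triangulations of a closed surface of positive genus with the same
vertex set are related by isotopies and diagonal flips (see Hatcher
\cite{hatcher}). The numbers of vertices can be made equal by subdividing
triangles into three, and the vertex sets can then be matched by an
isotopy. So $\tau_1$ is joined to $\tau_2$, and $\tau'$ to $\tau$, by a
sequence of such moves and their inverses, through triangulations with a
bounded number of triangles. A flip or a subdivision is realized by one
singular tetrahedron mapping into the surface, and an isotopy by a prism
made of a bounded number of them.

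List the tetrahedra of $W_1$, then those realizing the moves from $\tau_1$
to $\tau_2$, then those of $W_2$, and finally those realizing the moves
from $\tau'$ to $\tau$. Their sum is a fundamental cycle for $(C_0,F)$ with
boundary $\tau$. The list may be arbitrarily long, but the boundary of each
partial sum has a bounded number of triangles. Straightening the partial
sums gives integer-valued functions $0=u_0,u_1,\ldots,u_n$ on $N$ such that
$\|Du_i\|$ is bounded, $\|u_i-u_{i-1}\|_1\le 2$, and
$\partial u_n=\str(\tau)$.

If $N$ is closed, then $u_n$ represents the fundamental class, so
$u_n=1=1_{C_0}$. Otherwise, $u_n-b$ and $1_{C_0}$ are compactly supported
and have the same boundary, so they are equal. In either case, we append
$u_{n+1}=1_{C_0}$ and $u_{n+2}=1_C$, and all the numbers $\|Du_i\|$ and
$\|u_i-u_{i-1}\|_1$ remain bounded. Let $X_i=\{u_i\ge1\}$. Since
$1_{X_i}=\min\{1,\max\{0,u_i\}\}$ is a $1$-Lipschitz function of $u_i$, the
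sets $X_i$ form the required sweepout.
\end{proof}

\section{Flux at infinity}
\label{flux}

In this section $N=\HH/\Gamma$ is an arbitrary hyperbolic $3$-manifold, and
$B_R$ is the open ball of radius $R$ about a basepoint in $N$.

Fix a smooth, non-negative, radial kernel on $\HH$ of integral $1$ which is
supported in the unit ball. Given a measurable set $X\subset N$ with
preimage $\til X\subset\HH$, the convolution of $1_{\til X}$ with this
kernel descends to a smooth function $\phi_X:N\to[0,1]$.

\begin{lemma}\label{smoothing}
There is a universal constant $c$ such that, for all measurable
$X,Y\subset N$ and all $R>0$,
\begin{enumerate}
\item $|\nabla\phi_X|\le c$ and
$\int_{B_R}|\nabla\phi_X|^2\le c\,P(X;B_{R+2})$;
\item $\|\phi_X-1_X\|_1\le c\,P(X)$;
\item $\|\phi_X-\phi_Y\|_2^2+\|\nabla\phi_X-\nabla\phi_Y\|_2^2
\le c\,\vol(X\sd Y)$.
\end{enumerate}
Moreover, if $P(X)<\infty$ and $\epsilon>0$, then
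$\min\{\phi_X,1-\phi_X\}$ tends to $0$ at infinity in
$\{\inj\ge\epsilon\}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smoothing}]
For $y\in N$, let $\til y$ be a lift of $y$, let $B$ be the ball of radius
$2$ about $\til y$, and set
\[ a(y)=\min\{\vol(B\cap\til X),\ \vol(B-\til X)\}. \]
Each of the three quantities
\[ |\nabla\phi_X(y)|,\qquad \min\{\phi_X(y),1-\phi_X(y)\},\qquad
\int_{B(\til y,1)}|\phi_X-1_{\til X}| \]
is at most a universal multiple of $a(y)$. By the Poincar\'e inequality in
$B$, $a(y)$ is at most a universal multiple of
\[ P(\til X;B)=\int_N n(y,z)\,d|D1_X|(z), \]
where $n(y,z)$ is the number of lifts of $z$ in $B$. The function $n$ is
symmetric and vanishes when $d(y,z)\ge2$, and $\int_Nn(y,z)\,dy=\vol(B)$.
Since $a\le\vol(B)$, integrating over $y$ gives (1) and (2). If
$\inj(y)\ge\epsilon$, then $n(y,z)$ is bounded in terms of $\epsilon$,
which gives the last assertion.

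Finally, $\phi_X-\phi_Y$ and its gradient are bounded at $y$ by a universal
multiple of $\vol(B\cap(\til X\sd\til Y))$. This function of $y$ is at most
$\vol(B)$ and has integral $\vol(B)\vol(X\sd Y)$, which gives (3).
\end{proof}

A connected, locally finite graph has only countably many sets of vertices
with finite edge boundary. The corresponding statement holds in $N$, in
spite of its thin part. Say that $X$ and $Y$ are {\em almost equal} if
$\vol(X\sd Y)<\infty$.

\begin{proposition}\label{countable}
Up to almost equality, $N$ contains only countably many sets of finite
perimeter.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{countable}]
By the Margulis lemma, we may choose $\epsilon>0$ so that each component of
$\{\inj<\epsilon\}$ is a tube or a cusp, isometric to a set $\{r<r_0\}$ as
in Lemma \ref{elementary}. Let $T=\{\inj\ge\epsilon/4\}$. The components of
$N-T$ have disjoint closures and connected boundaries, so $T$ is connected.

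Choose $\delta>0$ so that every function $\phi_X$ varies by at most $1/8$
over a distance $2\delta$. Take a maximal $\delta$-separated subset of $T$,
and join two of its points by an edge if their distance is less than
$2\delta$. The resulting graph is connected and locally finite. For a set
$X$ of finite perimeter, let $S(X)$ be the set of vertices at which
$\phi_X\ge1/2$. At the endpoints of an edge leaving $S(X)$ we have
$3/8\le\phi_X\le5/8$, so there are only finitely many such edges, by the
last part of Lemma \ref{smoothing}. These edges determine $S(X)$ up to
complementation. Hence there are countably many possibilities for $S(X)$.

It remains to show that if $S(X)=S(Y)$, then $Z=X\sd Y$ has finite volume.
We have $|\phi_X-\phi_Y|\le1/2$ at each vertex, and so
$|\phi_X-\phi_Y|\le3/4$ on $T$. Therefore
\[ |\phi_X-1_X|+|\phi_Y-1_Y|\ge 1/4 \quad\mbox{on } Z\cap T, \]
and $\vol(Z\cap T)$ is finite by Lemma \ref{smoothing}(2).

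The injectivity radius is $1$-Lipschitz, so there is a Lipschitz function
$\chi:N\to[0,1]$ which equals $1$ on $N-T$ and vanishes on
$\{\inj\ge\epsilon/2\}$. We apply Lemma \ref{elementary} to $\chi1_Z$ on
each component of $\{\inj<\epsilon\}$ and sum, obtaining
\[ 2\vol(Z-T)\le\|D(\chi1_Z)\|\le P(X)+P(Y)+\int_{Z\cap T}|\nabla\chi|
<\infty. \qedhere \]
\end{proof}

For the rest of this section we suppose that $N$ is {\em transient}, that
is, that it has a positive Green's function. Fix a smooth, compactly
supported function $\beta\ge0$ of integral $1$. Exhaust $N$ by smooth,
relatively compact domains $U_n$ containing the support of $\beta$, and let
$v_n$ solve $\Delta v_n=-\beta$ in $U_n$ with zero boundary values. By
transience, $v_n$ increases to a smooth function $v$, and
\[ \int_{U_n}|\nabla v_n|^2=\int\beta v_n\le\int\beta v. \]
So the vector fields $\theta_n=-\nabla v_n$, extended by zero, converge
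weakly in $L^2$ to $\theta=-\nabla v$, and
$\operatorname{div}\theta=\beta$. For a set $X$ of finite perimeter, we
define the {\em flux} of $X$ to be
\[ m(X)=\int_N\operatorname{div}(\phi_X\theta)
=\int_N\big(\beta\phi_X+\langle\theta,\nabla\phi_X\rangle\big). \]
The integral converges absolutely, by Lemma \ref{smoothing}(1).

If $f$ is smooth and both $f$ and $\nabla f$ lie in $L^2$, then $f\theta$
and its divergence are integrable. Since $N$ is complete, it follows by
cutting off that
\begin{equation}\label{stokes}
\int_N\big(\beta f+\langle\theta,\nabla f\rangle\big)=0.
\end{equation}

\begin{proposition}\label{fluxprop}
The flux $m$ takes only countably many values. If $X$ has finite perimeter
and $u$ is a harmonic function on $N$ with $u\le\phi_X$, then
$m(X)\ge\int\beta u$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{fluxprop}]
By Lemma \ref{smoothing}(3) and equation (\ref{stokes}), almost equal sets
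have the same flux. So the first assertion follows from Proposition
\ref{countable}.

Let $\nu$ be the outward normal to $\partial U_n$. Since $v_n\ge0$, we have
$\langle\theta_n,\nu\rangle\ge0$. The divergence theorem and Green's
formula give
\[ \int_{U_n}\big(\beta\phi_X+\langle\theta_n,\nabla\phi_X\rangle\big)
=\int_{\partial U_n}\phi_X\langle\theta_n,\nu\rangle
\ge\int_{\partial U_n}u\,\langle\theta_n,\nu\rangle=\int\beta u. \]
The left side tends to $m(X)$, by the weak convergence of $\theta_n$.
\end{proof}

\noindent
{\bf Remark:} The use of a square-integrable vector field to express
transience is the Kelvin--Nevanlinna--Royden criterion; see Lyons and
Sullivan \cite{ls}. In classical terms, $m(X)$ is the $\beta$-average of
the harmonic part of $\phi_X$ in its Royden decomposition. One may think of
it as the probability that Brownian motion ends up in $X$.

\section{Geometric limits}
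\label{limits}

A sequence $\{\Gamma_j\}$ of Kleinian groups converges {\em geometrically}
to a Kleinian group $\Gamma$ if it converges to $\Gamma$ in the Chabauty
topology on closed subsets of ${\rm PSL}_2({\bf C})$. This topology is
metrizable. Fix an origin $o\in\HH$, and use its images as basepoints in
$N_j=\HH/\Gamma_j$ and $N=\HH/\Gamma$. Geometric convergence provides radii
$R_j\to\infty$ and smooth embeddings $f_j:B_{R_j}\to N_j$ of balls in $N$,
which are locally bi-Lipschitz with constants tending to $1$, and whose
lifts converge to the identity on compact subsets of $\HH$. For each
$\epsilon>0$, the Kleinian groups whose quotients have injectivity radius
at least $\epsilon$ at the basepoint form a compact set. (See Chapter E of
Benedetti and Petronio \cite{bp}.)

Any Hausdorff limit $\Lambda_\infty$ of the sets $\Lambda(\Gamma_j)$ is
$\Gamma$-invariant. It contains the fixed points of the non-trivial
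elements of $\Gamma$, and hence contains $\Lambda(\Gamma)$.

The following proposition is the heart of the proof.

\begin{proposition}\label{noflux}
Let $\{\Gamma_j\}$ converge geometrically to $\Gamma$, and suppose that $N$
is transient. Let $C_j\subset N_j$ be sets which have $w$-sweepouts, for a
fixed $w$, and suppose that the sets $f_j^{-1}(C_j)$ converge in
$L^1_{\rm loc}$ to $C\subset N$. Then $C$ has finite perimeter and
$m(C)=0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{noflux}]
Pulling back the sweepouts, we obtain for each large $j$ a sequence of
subsets $\emptyset=X_{j,0},\ldots,X_{j,n_j}=f_j^{-1}(C_j)$ of $B_{R_j}$
with
\[ P(X_{j,i};B_{R_j})\le2w\quad\mbox{and}\quad
\vol(X_{j,i-1}\sd X_{j,i})\le2w. \]
By lower semicontinuity, $P(C)\le2w$. Suppose that $m(C)\ne0$, and let $s$
be any number strictly between $0$ and $m(C)$. We will find a set of finite
perimeter with flux $s$, contradicting Proposition \ref{fluxprop}.

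For $R$ so large that $B_R$ contains the support of $\beta$, set
\[ m_R(X)=\int_{B_R}\big(\beta\phi_X+\langle\theta,\nabla\phi_X\rangle\big)
\quad\mbox{and}\quad
\eta_R=\sqrt{2cw}\;\|\theta\|_{L^2(N-B_R)}. \]
Then $\eta_R\to0$ as $R\to\infty$, and each $m_R$ is continuous under
$L^1_{\rm loc}$ convergence of sets. If $\vol(X\sd Y)\le2w$, then equation
(\ref{stokes}) and Lemma \ref{smoothing}(3) give
\[ |m_R(X)-m_R(Y)|
=\Big|\int_{N-B_R}\langle\theta,\nabla\phi_X-\nabla\phi_Y\rangle\Big|
\le\eta_R. \]
So the numbers $m_R(X_{j,i})$ pass from $0$ to $m_R(f_j^{-1}(C_j))$ in
steps of size at most $\eta_R$.

If $R$ is a large integer, then $s$ lies strictly between $0$ and $m_R(C)$.
We may therefore choose $j$ so that $R_j\ge R+2$ and $s$ lies between $0$
and $m_R(f_j^{-1}(C_j))$. One of the sets $X_{j,i}$, which we call $Y_R$,
then satisfies
\[ |m_R(Y_R)-s|\le\eta_R\quad\mbox{and}\quad P(Y_R;B_{R+2})\le2w. \]
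By the compactness theorem for functions of bounded variation, a
subsequence of $\{Y_R\}$ converges in $L^1_{\rm loc}$ to a set $Y$ with
$P(Y)\le2w$.

Fix a large $R_0$. For $R>R_0$, Lemma \ref{smoothing}(1) gives
\[ |m_R(Y_R)-m_{R_0}(Y_R)|
\le\|\theta\|_{L^2(N-B_{R_0})}\,\|\nabla\phi_{Y_R}\|_{L^2(B_R)}
\le\eta_{R_0}. \]
Letting $R\to\infty$ along the subsequence, we find that
$|m_{R_0}(Y)-s|\le\eta_{R_0}$. Letting $R_0\to\infty$, we conclude that
$m(Y)=s$.
\end{proof}

We need two further results. The first is the strong form of the density
theorem; see Corollary 12.3 of Namazi and Souto \cite{ns}, and also Ohshika
\cite{ohshika}.

\begin{theorem}[Strong density]\label{density}
If $\Gamma$ is a non-elementary, finitely generated Kleinian group, then
there are discrete, faithful representations
$\rho_n:\Gamma\to{\rm PSL}_2({\bf C})$ with geometrically finite images
such that $\{\rho_n\}$ converges algebraically to the inclusion and
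$\{\rho_n(\Gamma)\}$ converges geometrically to $\Gamma$.
\end{theorem}

For large $n$, the embedding of a compact core for $\HH/\Gamma$ in
$\HH/\rho_n(\Gamma)$ given by geometric convergence induces the isomorphism
$\rho_n$, so its image is again a compact core. Thus $\rho_n(\Gamma)$ has
the same genus as $\Gamma$.

The second result holds with no finiteness assumption.

\begin{theorem}[Sullivan \cite{sullivan}]\label{hts}
If a hyperbolic $3$-manifold $\HH/\Gamma$ is not transient, then its
geodesic flow is ergodic and the conical limit set of $\Gamma$ has full
measure in $\Chat$.
\end{theorem}

For a measurable set $A\subset\Chat$, let $h_A(y)$ denote the visual
measure of $A$ seen from $y\in\HH$, normalized so that the sphere has
measure $1$. The function $h_A$ is harmonic. As in Ahlfors' treatment of
geometrically finite groups \cite{ahlfors}, we apply this to the limit set.

\begin{theorem}\label{main}
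Let $\{\Gamma_j\}$ be a sequence of non-elementary, finitely generated
Kleinian groups of bounded genus which converges geometrically to a
Kleinian group $\Gamma$, and suppose that $\{\Lambda(\Gamma_j)\}$ converges
in the Hausdorff topology to $\Lambda_\infty$. Then either
\begin{enumerate}
\item $\Lambda_\infty$, and hence its subset $\Lambda(\Gamma)$, has measure
zero; or
\item $\Lambda(\Gamma)=\Chat$ and the geodesic flow of $\HH/\Gamma$ is
ergodic.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{hts}, it suffices to derive a contradiction from the
assumptions that $N=\HH/\Gamma$ is transient and that $\Lambda_\infty$ has
positive measure.

By Theorem \ref{density}, there is a geometrically finite group $\Gamma_j'$
of the same genus as $\Gamma_j$, within $1/j$ of $\Gamma_j$ in a metric for
the Chabauty topology, such that $\Lambda(\Gamma_j)$ lies in the
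$1/j$-neighborhood of $\Lambda(\Gamma_j')$. Replacing $\Gamma_j$ by
$\Gamma_j'$ and passing to a subsequence leaves $\Gamma$ unchanged and can
only enlarge $\Lambda_\infty$. So we may assume that each $\Gamma_j$ is
geometrically finite.

By Proposition \ref{width}, the convex cores $C_j={\cal C}(N_j)$ have
$w$-sweepouts for a fixed $w$. In particular $P(C_j)\le w$, so after
passing to a subsequence the sets $f_j^{-1}(C_j)$ converge in
$L^1_{\rm loc}$ to a set $C\subset N$. Let $K\subset\HH$ be the convex hull
of $\Lambda_\infty$. An interior point of $K$ is interior to a finite ideal
polyhedron with vertices in $\Lambda_\infty$, and so has a neighborhood
which lies in the convex hull of $\Lambda(\Gamma_j)$ for all large $j$.
Since the lifts of $f_j$ converge to the identity, $\til C$ contains almost
every point of the interior of $K$.

The function $h=h_{\Lambda_\infty}$ is $\Gamma$-invariant, so it descends
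to $N$. Let $\kappa=1/(1+e^2)$, which is the visual measure of the disk at
infinity of a half-space, seen from a point at distance $1$ from the
half-space. We claim that the harmonic function
\[ u=\frac{h-1+\kappa}{\kappa} \]
satisfies $u\le\phi_C$. If the unit ball about $y\in\HH$ lies in the
interior of $K$, then $\phi_C(y)=1\ge u(y)$. If it does not, then $y$ is
within distance $1$ of a half-space whose open disk at infinity misses
$\Lambda_\infty$. In this case $h(y)\le1-\kappa$, so
$u(y)\le0\le\phi_C(y)$. This proves the claim.

Along a ray to a density point of $\Lambda_\infty$, the function $h$ tends
to $1$. So $u$ is positive on a non-empty open set, and we choose the
function $\beta$ of Section \ref{flux} to be supported there. Proposition
\ref{fluxprop} now gives $m(C)\ge\int\beta u>0$, which contradicts
Proposition \ref{noflux}.
\end{proof}

We record two cases in which the bound on the genus follows from algebra.

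\begin{corollary}\label{algebraic}
Let $\Gamma$ be a Kleinian group, and suppose that either
\begin{enumerate}
\item $\Gamma$ is a geometric limit of Kleinian groups isomorphic to a
fixed finitely generated, non-abelian group $G$; or
\item there is an integer $k$ such that every finite subset of $\Gamma$
lies in a free subgroup of rank at most $k$.
\end{enumerate}
Then either $\Lambda(\Gamma)$ has measure zero, or $\Lambda(\Gamma)=\Chat$
and the geodesic flow of $\HH/\Gamma$ is ergodic.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{algebraic}]
In case (1), the compact cores of the approximating manifolds fall into
finitely many homeomorphism types. This follows from Mostow rigidity if
they are closed, and otherwise from the finiteness of the number of Haken
manifolds with fundamental group $G$ (see Swarup \cite{swarup}). So the
genus is bounded.

In case (2), we may assume that $\Gamma$ is non-elementary. Being
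countable, it is an increasing union, and hence the geometric limit, of
non-abelian free groups of rank at most $k$. Their compact cores are
handlebodies of genus at most $k$.

In both cases we apply Theorem \ref{main} to a subsequence along which the
limit sets converge.
\end{proof}

Since Theorem \ref{main} controls $\Lambda_\infty$, and not only
$\Lambda(\Gamma)$, it also yields uniform statements about finitely
generated groups. We give $\Chat$ the visual metric from $o$.

\begin{corollary}\label{uniform}
Given $g$ and $\epsilon>0$, there exist $\delta>0$ and $R>0$ with the
following properties. Let $\Gamma$ be a non-elementary, finitely generated
Kleinian group of genus at most $g$, and suppose that $N=\HH/\Gamma$ has
injectivity radius at least $\epsilon$ at the image $x$ of $o$.
\begin{enumerate}
\item If $\Omega(\Gamma)$ contains a disk of radius $\epsilon$, then the
$\delta$-neighborhood of $\Lambda(\Gamma)$ has area less than $\epsilon$.
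\item If the metric ball $B(x,R)$ lies in ${\cal C}(N)$, then every
harmonic function $u:B(x,R)\to[0,1]$ satisfies $|\nabla u(x)|<\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{uniform}]
Suppose that $\Gamma_j$ is a counterexample for $\delta=1/j$ and $R=j$.
After passing to a subsequence, we may assume that the same part fails for
all $j$, that $\{\Gamma_j\}$ converges geometrically to a Kleinian group
$\Gamma_\infty$, and that the limit sets converge to $\Lambda_\infty$.

If (1) fails, then $\Lambda_\infty\ne\Chat$, so $\Lambda_\infty$ has
measure zero by Theorem \ref{main}. It therefore has a neighborhood of area
less than $\epsilon$. For large $j$ this contains the $1/j$-neighborhood of
$\Lambda(\Gamma_j)$, which is a contradiction.

If (2) fails, then $\Lambda_\infty=\Chat$, so the geodesic flow of
$\HH/\Gamma_\infty$ is ergodic. Hence $\Gamma_\infty$ acts ergodically on
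$\Chat$, and every bounded $\Gamma_\infty$-invariant harmonic function is
constant. However, the lifts of the offending functions subconverge to such
a function whose gradient at $o$ has length at least $\epsilon$.
\end{proof}

\noindent
{\bf Remarks:} (1) Some bound on the complexity of the groups $\Gamma_j$ is
necessary, since every Kleinian group is a geometric limit of its finitely
generated subgroups. The proof applies to any sequence whose convex cores
have $w$-sweepouts for a fixed $w$.

(2) It is also necessary that the limit group be discrete. Take
quasifuchsian punctured torus groups converging to a doubly degenerate
group. Conjugate them so that a cusp subgroup is generated by
$z\mapsto z+t_j$ with $t_j>0$, and so that the smallest horizontal strip
containing $\Lambda(\Gamma_j)-\{\infty\}$ is $|{\rm Im}\,z|\le1$. Then
$t_j\to0$, and the limit sets converge to the closure of this strip. The
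same example shows that the bound on the injectivity radius at $x$ cannot
be omitted from Corollary \ref{uniform}(1).

(3) For closed manifolds, Theorem \ref{main} says that the Heegaard genus
tends to infinity along any sequence with a transient geometric limit. When
the limit is $\HH$, this is the qualitative content of \cite{bcw}.

\section{Limits of visual cores}
\label{visual}

Following Anderson and Canary \cite{ac}, the {\em visual hull}
$\til{\cal V}(\Gamma)$ of a Kleinian group is the set of points $y\in\HH$
such that $h_\Delta(y)\le1/2$ for every component $\Delta$ of
$\Omega(\Gamma)$, and the {\em visual core} is its quotient by $\Gamma$. A
point at which some $h_\Delta$ equals $1/2$ always lies in
$\til{\cal V}(\Gamma)$, since the other components together have measure at
most $1/2$ there.

Proposition 2.1 of \cite{ac} determines when the visual core of a finitely
generated group is empty. Its proof needs finite generation only to see
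that a limit set has measure zero, so it now extends to geometric limits.

\begin{corollary}\label{nonempty}
Let the Kleinian group $\Gamma$ be a geometric limit of non-elementary,
finitely generated Kleinian groups of bounded genus. Then its visual core
is empty exactly when $\Omega(\Gamma)$ has a single component.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{nonempty}]
If $\Omega(\Gamma)$ is empty, then $\til{\cal V}(\Gamma)=\HH$. If it has a
single component, then $h_{\Omega(\Gamma)}=1$ by Theorem \ref{main}. If it
has more than one, then for each component $\Delta$ the function $h_\Delta$
has infimum $0$ and supremum $1$, and so takes the value $1/2$.
\end{proof}

Along a geometrically convergent sequence, one component of
$\Omega(\Gamma_j)$ may break into many. Our last result says that, once
this is recorded, the harmonic measures and the visual hulls converge.
Convergence of closed subsets of $\HH$ is meant in the Chabauty sense.

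\begin{theorem}\label{vislimit}
In the situation of Theorem \ref{main}, suppose that
$\Lambda_\infty\ne\Chat$. After passing to a subsequence, there is a
$\Gamma$-invariant partition ${\cal U}$ of $\Chat-\Lambda_\infty$ into open
sets with the following properties.
\begin{enumerate}
\item For each $U\in{\cal U}$ there are components $\Delta_j(U)$ of
$\Omega(\Gamma_j)$, defined for large $j$, such that the area of
$\Delta_j(U)\sd U$ tends to $0$.
\item The visual hulls $\til{\cal V}(\Gamma_j)$ converge to
\[ \{y\in\HH \:|\: h_U(y)\le 1/2 \mbox{ for all } U\in{\cal U}\}. \]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{vislimit}]
Choose a point in each component $D$ of $\Chat-\Lambda_\infty$. For large
$j$ this point lies in a component $\Delta_j(D)$ of $\Omega(\Gamma_j)$, and
each compact subset of $D$ eventually lies in $\Delta_j(D)$. By a diagonal
argument we may assume that, for each pair $D,D'$, the components
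$\Delta_j(D)$ and $\Delta_j(D')$ are either eventually equal or eventually
distinct. The first alternative defines an equivalence relation, and we let
${\cal U}$ consist of the unions of the equivalence classes. For each $U$
we choose $D\subset U$ and set $\Delta_j(U)=\Delta_j(D)$. If
$\gamma_j\in\Gamma_j$ converges to $\gamma\in\Gamma$, then
$\gamma_j(\Delta_j(D))=\Delta_j(\gamma(D))$ for large $j$, so ${\cal U}$ is
$\Gamma$-invariant.

A point of $U$ eventually lies in $\Delta_j(U)$, and a point of any other
member of ${\cal U}$ eventually does not. By Theorem \ref{main}, these two
cases account for almost every point of $\Chat$. So (1) follows from
dominated convergence.

Let $H_j$ be the maximum of $h_\Delta$ over the components $\Delta$ of
$\Omega(\Gamma_j)$, and let $H$ be the maximum of $h_U$ over
$U\in{\cal U}$. Given $\epsilon>0$, finitely many members of ${\cal U}$
cover all of $\Chat$ except a set of area less than $\epsilon$. By (1), the
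corresponding components of $\Omega(\Gamma_j)$ do the same for large $j$,
so that each of the remaining components has area less than $\epsilon$. It
follows that $H_j$ converges to $H$ locally uniformly.

Since $\til{\cal V}(\Gamma_j)=\{H_j\le1/2\}$, every accumulation point of
the visual hulls lies in $\{H\le1/2\}$, and every point of $\{H<1/2\}$
eventually lies in $\til{\cal V}(\Gamma_j)$. Suppose finally that
$H(y)=1/2$, so that $h_U(y)=1/2$ for some $U$. Then $U$ has neither zero
nor full measure, so $h_U$ is non-constant. By the maximum principle, it
takes values on both sides of $1/2$ in every ball about $y$. For large $j$
the same is true of $h_{\Delta_j(U)}$ in that ball. The ball therefore
contains a point where $h_{\Delta_j(U)}=1/2$, and this point lies in
$\til{\cal V}(\Gamma_j)$. This proves (2).
\end{proof}

\noindent
{\bf Remarks:} (1) If $\Lambda_\infty=\Lambda(\Gamma)$, then the limit in
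Theorem \ref{vislimit} is contained in $\til{\cal V}(\Gamma)$. The two are
equal if each member of ${\cal U}$ is connected.

(2) If the groups $\Gamma_j$ are quasifuchsian, then ${\cal U}$ has one or
two members. In the first case the visual hulls leave every compact set. In
the second case, if $U$ is either member, they converge to the level set
$\{h_U=1/2\}$.

\begin{thebibliography}{99}
\small

\bibitem{agol} I. Agol, Tameness of hyperbolic 3-manifolds,
arXiv:math/0405568.

\bibitem{ahlfors} L. V. Ahlfors, Fundamental polyhedrons and limit point
sets of Kleinian groups, {\em Proc. Nat. Acad. Sci. U.S.A.} 55 (1966).

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara, {\em Functions of
Bounded Variation and Free Discontinuity Problems}, Oxford University
Press, 2000.

\bibitem{ac} J. W. Anderson and R. D. Canary, The visual core of a
hyperbolic 3-manifold, arXiv:math/9903075.

\bibitem{bcw} D. Bachman, D. Cooper and M. E. White, Large embedded balls
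and Heegaard genus in negative curvature, {\em Algebr. Geom. Topol.} 4
(2004).

\bibitem{bp} R. Benedetti and C. Petronio, {\em Lectures on Hyperbolic
Geometry}, Springer, 1992.

\bibitem{bowditch} B. H. Bowditch, An upper bound for injectivity radii in
convex cores, {\em Groups Geom. Dyn.} 7 (2013).

\bibitem{bbes} J. Brock, K. Bromberg, R. Evans and J. Souto, Tameness on
the boundary and Ahlfors' measure conjecture, {\em Publ. Math. IH\'ES} 98
(2003).

\bibitem{buser} P. Buser, {\em Geometry and Spectra of Compact Riemann
Surfaces}, Birkh\"auser, 1992.

\bibitem{cg} D. Calegari and D. Gabai, Shrinkwrapping and the taming of
hyperbolic 3-manifolds, {\em J. Amer. Math. Soc.} 19 (2006).

\bibitem{canary} R. D. Canary, Ends of hyperbolic 3-manifolds, {\em J.
Amer. Math. Soc.} 6 (1993).

\bibitem{em} D. B. A. Epstein and A. Marden, Convex hulls in hyperbolic
space, a theorem of Sullivan, and measured pleated surfaces, in {\em
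Analytical and Geometric Aspects of Hyperbolic Space}, Cambridge University
Press, 1987.

\bibitem{hatcher} A. Hatcher, On triangulations of surfaces, {\em Topology
Appl.} 40 (1991).

\bibitem{hs} K. Husz\'ar and J. Spreer, 3-manifold triangulations with
small treewidth, arXiv:1812.05528.

\bibitem{ls} T. Lyons and D. Sullivan, Function theory, random paths and
covering spaces, {\em J. Differential Geom.} 19 (1984).

\bibitem{mms} D. McCullough, A. Miller and G. A. Swarup, Uniqueness of
cores of non-compact 3-manifolds, {\em J. London Math. Soc.} 32 (1985).

\bibitem{ns} H. Namazi and J. Souto, Non-realizability and ending
laminations: proof of the density conjecture, {\em Acta Math.} 209 (2012).

\bibitem{ohshika} K. Ohshika, Realising end invariants by limits of
minimally parabolic, geometrically finite groups, {\em Geom. Topol.} 15
(2011).

\bibitem{os} K. Ohshika and T. Soma, Geometry and topology of geometric
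limits I, arXiv:1002.4266.

\bibitem{sullivan} D. Sullivan, On the ergodic theory at infinity of an
arbitrary discrete group of hyperbolic motions, in {\em Riemann Surfaces
and Related Topics}, Ann. of Math. Studies 97, Princeton University Press,
1981.

\bibitem{swarup} G. A. Swarup, Two finiteness properties in 3-manifolds,
{\em Bull. London Math. Soc.} 12 (1980).

\end{thebibliography}

\end{document}
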